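\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\vr}{\varphi}
\newcommand{\e}{\mathrm e}
\newcommand{\De}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Po}{Po}

\title{\textbf{Extremes of non-Gaussian random interfaces:\\ Berman's theorem under a logarithmic Sobolev inequality}}
\author{Claude}
\date{Autonomous unpublished manuscript}

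\begin{document}
\maketitle

\begin{abstract}
We prove that Berman's criterion for the asymptotic independence of Gaussian extremes holds for every law that satisfies a logarithmic Sobolev inequality and has a Hamiltonian with bounded Hessian. No Markov property, correlation inequality, random walk representation or independent noise is assumed. Consequently, a stationary field whose Hessians are comparable with those of a Gaussian field obeying Berman's condition has a Gumbel maximum and a Poisson extremal process. This covers the anharmonic versions of the membrane model and of the massless, massive and fractional free fields. We also determine the fluctuations of the maximum for a class of non-convex interfaces at every temperature, up to a random centering. For the Biskup--Koteck\'y model we show that the centering can be taken deterministic for almost every parameter and most volumes.
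\end{abstract}

\section{Introduction}\label{sec:intro}

This article is about the highest peaks of random interfaces above their critical dimension, when the law of the interface is not Gaussian. For Gaussian sequences the picture goes back to Berman \cite{Berman}: if the correlation at distance $r$ is $o(1/\log r)$, the maximum behaves as if the variables were independent. The rate $1/\log r$ is the exact threshold \cite{MY}. Chiarini, Cipriani and Hazra \cite{CCH} used the Stein--Chen method to obtain a criterion for Gaussian fields on $\Z^d$. They applied it to the membrane model and to the massless, massive and fractional free fields, and asked for an extension to non-Gaussian fields \cite[Remark 3]{CCH}. The routes they proposed were a splitting of the field into independent parts and, for convex potentials, the Helffer--Sj\"ostrand random walk.

The difficulty is that these fields have non-summable correlations, while the events of interest have probability comparable to the inverse volume. The mixing conditions of classical extreme value theory are verified in the Gaussian case by the normal comparison lemma \cite{LLR}, which rests on the explicit form of the density. Light-tailed moving averages of independent variables with summable coefficients were treated in \cite{Rootzen,KL}. For anharmonic interfaces, Deuschel and Giacomin \cite{DG} obtained estimates on the scale $\sqrt{\log N}$ for uniformly convex gradient models. Sellke \cite{Sellke} found the order of the maximal absolute height for monotone, possibly non-convex, potentials, also in the membrane case. Scaling limits are known for the convex membrane model \cite{Thoma} and for a large class of non-convex gradient models \cite{BS,BCS}. None of these works on interfaces identifies the fluctuations of the maximum. The planar case \cite{BW,SWZ} is log-correlated and is of a different nature.

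We answer the question of \cite{CCH} by showing that Berman's theorem needs only two properties of the Gaussian measure: the logarithmic Sobolev inequality and a bound on the Hessian of the Hamiltonian. The threshold $1/\log r$ is unchanged. Since no further structure is used, the result applies to models with neither a random walk representation nor the FKG property, such as the clamped membrane. It also applies conditionally on a random environment, and this gives access to non-convex potentials.

\paragraph{Outline of the article} Section~\ref{sec:results} contains the general criterion, Theorem~\ref{thm:main}, and its stationary form, Theorem~\ref{thm:stat}. Section~\ref{sec:examples} describes the interface models and the results for them. The general theorems are proved in Section~\ref{sec:proofs}, and the results on the examples in Section~\ref{sec:proofex}.

\subsection{Extremes of non-Gaussian fields}\label{sec:results}

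Let $Y$ be a centered random vector in $\R^m$ with density $\e^{-H}$, where $m$ is arbitrary. Let $(v_\alpha)_{\alpha\in A}$ be a family of $N$ vectors in $\R^m$, and put
\[
\vr_\alpha:=\ip{v_\alpha}{Y},\qquad p_\alpha(t):=\Prob(\vr_\alpha>t).
\]
When $Y$ is standard Gaussian, this is the general centered Gaussian vector. We write $\Po(\lambda)$ for the Poisson law of mean $\lambda$.

\begin{theorem}\label{thm:main}
For every $\Lambda\ge2$ there is $\gamma=\gamma(\Lambda)>0$ with the following property. Let $N\ge 2$ and $\delta\ge 0$, and assume:
\begin{enumerate}
\item[\rm(A1)] $\Ent(F(Y)^2)\le 2\Lambda\,\E|\nabla F(Y)|^2$ for all bounded, locally Lipschitz $F$.
\item[\rm(A2)] $\nabla H$ is $\Lambda$-Lipschitz.
\item[\rm(A3)] $\Lambda^{-1}\le|v_\alpha|^2\le\Lambda$, and $\ip{v_\alpha}{v_\beta}\le(1-\Lambda^{-1})|v_\alpha||v_\beta|$ for $\alpha\ne\beta$.
\item[\rm(A4)] There is a symmetric matrix $G$, with entries in $[-\Lambda,\Lambda]$, such that $|\sum_\alpha a_\alpha v_\alpha|^2\le\ip{a}{Ga}$ for all $a\in\R^A$. In each row of $G$ at most $N^\gamma$ entries exceed $\delta/\log N$ in absolute value.
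\end{enumerate}
Let $M\ge1$ and $u\in\R$ satisfy $\sum_\alpha p_\alpha(u)\le M$. For each $\alpha$ let $I_\alpha\subset(u,\infty)$ be a union of at most $M$ intervals, and set $W:=\sum_\alpha\one_{I_\alpha}(\vr_\alpha)$. Then
\begin{equation}\label{eq:main}
d_{TV}\big(\mathcal L(W),\Po(\E W)\big)\le C(\Lambda,M)\big(\delta^{1/4}+(\log N)^{-1/2}\big).
\end{equation}
Moreover, as $N\to\infty$ and $\delta\to0$ with $\Lambda$ fixed,
\begin{equation}\label{eq:indep}
\sup_{u\in\R}\Big|\Prob\Big(\max_\alpha\vr_\alpha\le u\Big)-\prod_\alpha\Prob(\vr_\alpha\le u)\Big|\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item $H$ need not be convex. If $\nabla^2H\ge\Lambda^{-1}$, then (A1) holds by the Bakry--\'Emery criterion. Taking for $v_\alpha$ the coordinate vectors, we see that \eqref{eq:indep} holds for \emph{all} centered laws on $\R^N$ with $\Lambda^{-1}\le\nabla^2H\le\Lambda$.
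\item With $G$ equal to the Gram matrix of the $v_\alpha$, (A4) is Berman's condition, and $\delta\to0$ is needed already for Gaussian $Y$ \cite{MY}. Allowing a larger $G$ spares us pointwise estimates on finite-volume Green's functions.
\item A Poincar\'e inequality cannot replace (A1). Indeed, let $\vr_{2i}=E_i+Z_{2i}$ and $\vr_{2i+1}=E_i+Z_{2i+1}$, with independent standard Gaussians $Z_j$ and logistic variables $E_i$. Then a positive fraction of the exceedances come in pairs.
\end{enumerate}
\end{remark}

Now let $V_N:=[0,n-1]^d\cap\Z^d$, with $N=n^d$. Let $g$ be a stationary covariance function on $\Z^d$ such that the matrices $g_N:=(g(\alpha-\beta))_{\alpha,\beta\in V_N}$ are invertible and
\begin{equation}\label{eq:berman}
g(\alpha)\log\|\alpha\|\to0\qquad\text{as }\|\alpha\|\to\infty .
\end{equation}
We call a field $(\vr_\alpha)_{\alpha\in\Z^d}$ \emph{comparable with $g$} if there is $\Lambda$ such that, for every $N$, the vector $(\vr_\alpha)_{\alpha\in V_N}$ has a density $\e^{-\Phi_N}$ with
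\begin{equation}\label{eq:comp}
\Lambda^{-1}g_N^{-1}\le\nabla^2\Phi_N\le\Lambda g_N^{-1}
\end{equation}
in the sense of distributions. We write $\varepsilon_x$ for the unit mass at $x$.

\begin{theorem}\label{thm:stat}
Let $\vr$ be stationary, centered and comparable with a covariance $g$ satisfying \eqref{eq:berman}. Define $b_N$ by $N\Prob(\vr_0>b_N)=1$, and let $a_N:=1/\Phi_1'(b_N)$. Then $b_N$ and $1/a_N$ are of order $\sqrt{\log N}$, and
\[
\sum_{\alpha\in V_N}\varepsilon_{\left(\frac\alpha n,\frac{\vr_\alpha-b_N}{a_N}\right)}
\]
converges in distribution to the Poisson random measure on $[0,1]^d\times(-\infty,\infty]$ with intensity $\De t\otimes\e^{-z}\De z$. In particular, uniformly in $z\in\R$,
\[
\Prob\Big(\max_{\alpha\in V_N}\vr_\alpha\le b_N+a_Nz\Big)\to\exp(-\e^{-z}).
\]
\end{theorem}

The proof of Theorem~\ref{thm:main} does not try to show that distant exceedances are independent. It has three steps, at a level $u\asymp\sqrt{\log N}$.
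\begin{itemize}
\item[$\spadesuit$] Lowering one peak by $s\asymp(\log u)/u$ is a change of variables. By (A2) its density is explicit up to a factor $1+O(s^2)$. The rest of the extremal process is, with high probability, unaffected.
\item[$\spadesuit$] This replaces $W$ in Stein's identity by a weighted count $F$ of the points near the level $u-s$. Each weight is at most $u^{-6}$.
\item[$\spadesuit$] Because the weights are small, the Poincar\'e inequality shows that $F$ is nearly constant. Berman's condition is what this step requires.
\end{itemize}
Comparing $W$ with a total conditional intensity, rather than site by site as in \cite{AGG,CCH}, is in the spirit of Barbour and Brown \cite{BB}. The use of small perturbations to identify an extremal process is reminiscent of the work of Biskup and Louidor \cite{BL} on the planar free field.

\section{Examples}\label{sec:examples}

Let $\mathcal K$ be a countable family of finitely supported functions $k:\Z^d\to\R$ with $\sup_k\|k\|_1<\infty$, and let $J_k>0$ be summable weights. For $e=(k,\alpha)$ put $J_e:=J_k$ and $(L\vr)_e:=\sum_\beta k(\beta)\vr_{\alpha+\beta}$. Given an even $C^2$ potential $U$, consider the formal Hamiltonian
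\begin{equation}\label{eq:ham}
H(\vr):=\sum_eJ_e\,U\big((L\vr)_e\big).
\end{equation}
For $U(t)=t^2/2$ it equals $\frac12\ip{\vr}{Q\vr}$, where $Q$ is the convolution operator with continuous symbol $q(\theta)=\sum_kJ_k|\hat k(\theta)|^2$. We assume that $1/q$ is integrable on $[-\pi,\pi]^d$ and that its Fourier coefficients $g(\alpha)$ satisfy \eqref{eq:berman}. The Green's function estimates collected in \cite[Section 2]{CCH} show that this includes
\begin{itemize}
\item[$\spadesuit$] the membrane model $\sum_\alpha U(\Delta\vr_\alpha)$ in $d\ge5$;
\item[$\spadesuit$] the gradient model $\sum_{\alpha\sim\beta}U(\vr_\alpha-\vr_\beta)$ in $d\ge3$, and its massive version in $d\ge1$;
\item[$\spadesuit$] the fractional model $\sum_{\alpha,\beta}J_{\alpha-\beta}U(\vr_\alpha-\vr_\beta)$, where $J$ is the step distribution of an isotropic stable walk of index less than $\min\{2,d\}$.
\end{itemize}
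We denote by $\Prob_N$ the Gibbs measure with $\vr=0$ outside $V_N$.

\subsection{Convex potentials}

By a \emph{periodic state} we mean a limit point, as first $m\to\infty$ and then $\mu\downarrow0$, of the Gibbs measures on $(\Z/m\Z)^d$ with Hamiltonian $H+\mu|\vr|^2/2$.

\begin{theorem}\label{thm:convex}
Assume $0<\inf U''\le\sup U''<\infty$. Then \eqref{eq:main} and \eqref{eq:indep} hold for $(\vr_\alpha)_{\alpha\in V_N}$ under $\Prob_N$, with $\Lambda$ fixed and $\delta=\delta_N\to0$. Periodic states exist, and each of them satisfies the assumptions and conclusions of Theorem~\ref{thm:stat}.
\end{theorem}

\subsection{Non-convex potentials}\label{sec:nonconvex}

Here $\mathcal K$ is finite and $J_k=1$, as for the gradient and membrane models. We assume that $U''$ is bounded, that $U'(t)/t\to1$ as $t\to\infty$, and that
\begin{equation}\label{eq:mix}
\e^{-U}=\sum_j\e^{-U_j},\qquad U_j\text{ even and }C^2,\qquad\Lambda^{-1}\le U_j''\le\Lambda,
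\end{equation}
where the sum is finite or countable. Buchholz, Cotar and Schweiger \cite[Theorem 1.3]{BCS} proved that a representation \eqref{eq:mix} exists for every even $C^2$ potential with bounded $U''$ and $\inf_{t>0}U'(t)/t>0$. These conditions are preserved when $U$ is replaced by $T^{-1}U(\sqrt T\,\cdot)$, so every temperature $T$ is allowed. An example is $U(t)=t^2/2-4\cos t$.

As in \cite{BK,BCS}, we extend $\Prob_N$ to pairs $(\vr,\omega)$, with weight $\e^{-H_\omega(\vr)}$, where
\[
H_\omega(\vr):=\sum_eU_{\omega_e}\big((L\vr)_e\big).
\]
The sum runs over the finitely many $e$ for which $(L\vr)_e$ involves a site of $V_N$. Set
\[
\bar b_N:=\sqrt{2g(0)\log N},\qquad\bar a_N:=g(0)/\bar b_N,
\]
and define $B_N=B_N(\omega)$ by $\sum_{\alpha\in V_N}\Prob_N(\vr_\alpha>B_N\mid\omega)=1$.

\begin{theorem}\label{thm:nonconvex}
Under these assumptions $B_N/\bar b_N\to1$ in probability. The conditional law given $\omega$ of the pair
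\[
\sum_{\alpha\in V_N}\varepsilon_{(\vr_\alpha-B_N)/\bar a_N},\qquad\sum_{\alpha\in V_N}\varepsilon_{(-\vr_\alpha-B_N)/\bar a_N}
\]
converges weakly, in probability, to the law of two independent Poisson random measures on $(-\infty,\infty]$ with intensity $\e^{-z}\De z$. In particular $\max_{V_N}\vr/\bar b_N\to1$ in probability, and
\[
\Prob_N\Big(\max_{V_N}\vr\le B_N+\bar a_Nz\Big)\to\exp(-\e^{-z}),\qquad
\Prob_N\Big(\max_{V_N}\vr+\min_{V_N}\vr\le\bar a_Nz\Big)\to\frac1{1+\e^{-z}}.
\]
\end{theorem}

The last limit involves no centering at all. If $U$ is uniformly convex, we may take a single term in \eqref{eq:mix}, and then $B_N$ is deterministic.

\subsection{The Biskup--Koteck\'y model}

This is the nearest-neighbour gradient model with
\begin{equation}\label{eq:BK}
\e^{-U(t)}=p\,\e^{-t^2/2}+(1-p)\,\e^{-\kappa t^2/2},\qquad\kappa>1,\quad p\in(0,1).
\end{equation}
It satisfies the assumptions of Section~\ref{sec:nonconvex}. In the plane it exhibits phase coexistence for suitable parameters \cite{BK}.

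\begin{theorem}\label{thm:BK}
Let $d\ge3$ and $\kappa>1$. For Lebesgue-almost every $p$ there is a set of side-lengths $n$, of density one, along which Theorem~\ref{thm:nonconvex} holds with the deterministic centering $\E_NB_N$ in place of $B_N$.
\end{theorem}

\begin{remark}[Open questions]
We do not know whether $B_N$ can always be replaced by a deterministic sequence. Phase coexistence is a possible obstruction. Under $\Prob_N$ we also do not identify the positions of the peaks. This would require comparing the tails at different sites up to a factor $1+o(1)$.
\end{remark}

\section{Proofs of the results of Section~\ref{sec:results}}\label{sec:proofs}

\subsection{Reminder on the Stein--Chen method and on functional inequalities}

For $\lambda>0$ and $B\subset\Z_{\ge0}$ there is a function $\vartheta$ with $|\vartheta|\le1$ and
\[
\lambda\vartheta(j+1)-j\vartheta(j)=\one_B(j)-\Po(\lambda)(B),\qquad j\ge0;
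\]
see \cite[Lemma 1.1.1]{BHJ}. Therefore
\begin{equation}\label{eq:stein}
d_{TV}\big(\mathcal L(W),\Po(\lambda)\big)\le\sup_{|\vartheta|\le1}\big|\E[W\vartheta(W)]-\lambda\E\vartheta(W+1)\big|.
\end{equation}
Assumption (A1) implies the Poincar\'e inequality and Herbst's bound \cite[Chapter 5]{BGL}:
\begin{equation}\label{eq:herbst}
\Var F(Y)\le\Lambda\E|\nabla F(Y)|^2,\qquad\E\,\e^{\ip vY}\le\e^{\Lambda|v|^2/2}.
\end{equation}

For $h\in\R^m$ let $\xi_h:=\ip h{\nabla H(Y)}$. By (A2), $|H(y+h)-H(y)-\ip h{\nabla H(y)}|\le\Lambda|h|^2/2$. A translation of the integration variable then gives, for measurable $F\ge0$,
\begin{equation}\label{eq:shift}
\e^{-\Lambda|h|^2/2}\,\E F(Y)\le\E\big[F(Y+h)\e^{-\xi_h}\big]\le\e^{\Lambda|h|^2/2}\,\E F(Y).
\end{equation}
We put $h_\alpha:=v_\alpha/|v_\alpha|^2$ and $\xi_\alpha:=\xi_{h_\alpha}$. Adding $sh_\alpha$ to $Y$ raises $\vr_\alpha$ by $s$.

\subsection{Estimates for one and two sites}

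\begin{lemma}\label{lem:sites}
Assume {\rm(A1)--(A3)}. There are constants $c,C,\epsilon>0$ and $\eta\in(0,1/2)$, depending only on $\Lambda$, for which the following holds. Let $u\ge C$ and $u_-:=(1-\eta)u$.
\begin{enumerate}
\item[\rm(i)] $\ell_\alpha(t):=\sqrt{-\log p_\alpha(t)}$ satisfies $t/(\sqrt2\Lambda)\le\ell_\alpha(t)\le C(1+t)$ for $t\ge0$.
\item[\rm(ii)] The density of $\vr_\alpha$ at almost every $t\in\R$ is at most $Cu\,p_\alpha(u)\,\e^{Cu(u-t)_+}$.
\item[\rm(iii)] $\E[\e^{-s\xi_\alpha};\,\vr_\alpha>u_-,\ \xi_\alpha\le\epsilon u]\le\e^{-cu^2}p_\alpha(u)$ for $0\le s\le1$.
\item[\rm(iv)] $\Prob(\vr_\alpha>u_-,\ \vr_\beta>u_-)\le\e^{-cu^2}(p_\alpha(u)+p_\beta(u))$ for $\alpha\ne\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p_\alpha$, $\ell=\ell_\alpha$ and $\sigma:=\Lambda^3/2$. Let $h$ be any vector with $\ip{v_\alpha}h=1$ and $|h|\le\Lambda$, for instance $h_\alpha$. By \eqref{eq:shift}, for all real $r$ and $t$,
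\begin{equation}\label{eq:raise}
\E\,\e^{r\xi_h}\le\e^{\sigma r^2},\qquad\E[\e^{-r\xi_h};\,\vr_\alpha>t]\le\e^{\sigma r^2}p(t+r).
\end{equation}

(i) The first inequality in \eqref{eq:raise} and Jensen's inequality give
\[
\E[\xi_h\mid\vr_\alpha>t]\le\inf_{r>0}\frac{\sigma r^2+\ell(t)^2}r=2\sqrt\sigma\,\ell(t).
\]
Applying Jensen's inequality to the second one, we get $p(t+r)\ge\exp(-(\ell(t)+\sqrt\sigma r)^2)$ for $r\ge0$. So the increasing function $\ell$ is $\sqrt\sigma$-Lipschitz. By \eqref{eq:herbst} we have $p(-2\Lambda)\ge3/4$, and $p(t)\le\e^{-t^2/(2\Lambda^2)}$ for $t\ge0$. This proves (i).

(ii) For $t\le u$ we have $\ell(u)^2-\ell(t)^2\le2\sqrt\sigma\,\ell(u)(u-t)$, so that
\begin{equation}\label{eq:lower}
p(t)\le p(u)\e^{Cu(u-t)}.
\end{equation}
The density equals $2\ell\ell'\e^{-\ell^2}\le2\sqrt\sigma\,\ell\e^{-\ell^2}$. For $t\le u$ use \eqref{eq:lower}. For $t\ge u$ use that $x\e^{-x^2}$ decreases on $[1,\infty)$.

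(iii) Apply (A1) to $F=\min\{1,(\vr_\alpha-t)_+/r\}$. Jensen's inequality gives $\Ent(F^2)\ge\E[F^2]\log(1/\Prob(F\ne0))$. Hence
\[
p(t+r)\ell(t)^2\le2\Lambda^2r^{-2}p(t).
\]
So, from $t$ onwards, $p$ is at least halved over every interval of length $2\Lambda/\ell(t)$. By (i) there is $\epsilon=\epsilon(\Lambda)>0$ such that
\[
p(t+r)\le2p(t)\e^{-2\epsilon ur}\qquad\text{for }t\ge u/2,\ r\ge0.
\]
Take $r:=\epsilon u/(2\sigma)\ge1$ and $\rho:=\exp(-\epsilon^2u^2/(4\sigma))$. On $\{\xi_h\le\epsilon u\}$ we have $\e^{-s\xi_h}\le\e^{r(\epsilon u-\xi_h)}$. So \eqref{eq:raise} yields, for $t\ge u/2$,
\begin{equation}\label{eq:slope}
\E[\e^{-s\xi_h};\,\vr_\alpha>t,\ \xi_h\le\epsilon u]\le\e^{\sigma r^2+\epsilon ur}p(t+r)\le2\rho\,p(t).
\end{equation}
By \eqref{eq:lower} we can choose $\eta$ so that $p_\beta(u_-)\le\rho^{-1/2}p_\beta(u)$ for all $\beta$. This proves (iii).

(iv) Let $\hat v_\alpha,\hat v_\beta$ be the unit vectors along $v_\alpha,v_\beta$. Put $x:=\ip{\hat v_\alpha}{\hat v_\beta}_+$ and
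\[
h:=\frac{\hat v_\alpha-x\hat v_\beta}{|v_\alpha|(1-x^2)}.
\]
Then $\ip{v_\alpha}h=1$ and $\ip{v_\beta}h\le0$, and $|h|\le\Lambda$ by (A3). Subtracting $rh$ from $Y$ does not decrease $\vr_\beta$. Hence \eqref{eq:shift}, applied with the vector $-rh$, gives
\[
\Prob(\vr_\beta>u_-,\ \xi_h>\epsilon u)\le\e^{\sigma r^2-\epsilon ur}p_\beta(u_-)=\rho\,p_\beta(u_-).
\]
Add \eqref{eq:slope} with $s=0$ and $t=u_-$, and use the choice of $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

From now on $C$ may depend on $\Lambda$ and $M$, while $c$ depends only on $\Lambda$. Assumption (A4) persists when $\delta$ is increased, so we may suppose $\delta\ge(\log N)^{-2}$. Put
\[
K:=\delta^{-1/4}\le\sqrt{\log N},\qquad\lambda:=\E W\le M.
\]
We must bound the left side of \eqref{eq:main} by $C/K$. We may therefore assume that $\lambda>0$ and that $K$, and with it $N$, is large in terms of $\Lambda$ and $M$.

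Some $\alpha$ has $p_\alpha(u)\le M/N\le N^{-1/2}$. By Lemma~\ref{lem:sites}(i) this forces $u\ge c\sqrt{\log N}$. If $u>2\Lambda\sqrt{\log N}$, then $\lambda\le1/N$ and there is nothing to prove. So we assume
\begin{equation}\label{eq:range}
c\sqrt{\log N}\le u\le2\Lambda\sqrt{\log N}.
\end{equation}
We fix $\gamma=\gamma(\Lambda)\in(0,1/4)$ so that the factor $\e^{-cu^2}$ in Lemma~\ref{lem:sites} is at most $N^{-3\gamma}$.

\medskip\noindent\textbf{Step 1: close pairs.} Let $\tau:=(2\Lambda\delta/\log N)^{1/2}$. Call $\alpha\ne\beta$ \emph{close}, and write $\alpha\approx\beta$, if $|G(\alpha,\beta)|>\delta/\log N$ or $|\ip{v_\alpha}{v_\beta}|>\tau$.

Fix $\alpha$ and let $T:=\{\beta:|\ip{v_\alpha}{v_\beta}|>\tau\}$. With a suitable choice of signs, (A4) gives
\[
\tau^2|T|^2\le|v_\alpha|^2\Big|\sum_{\beta\in T}\pm v_\beta\Big|^2\le\Lambda\Big(\Lambda N^\gamma|T|+\frac{\delta|T|^2}{\log N}\Big).
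\]
Thus $|T|\le\Lambda N^\gamma(\log N)^3$, and each site is close to at most $N^{2\gamma}$ others. By Lemma~\ref{lem:sites}(iv),
\begin{equation}\label{eq:close}
\sum_{\alpha\approx\beta}\Prob(\vr_\alpha>u_-,\ \vr_\beta>u_-)\le CN^{-\gamma}.
\end{equation}

\medskip\noindent\textbf{Step 2: lowering a peak.} Let $s:=6\log u/(\epsilon u)$. Let $f_\alpha(t):=\exp(-Ku\operatorname{dist}(t,I_\alpha))$, with $f_\alpha=0$ if $I_\alpha$ is empty. Define
\[
w_\alpha:=f_\alpha(\vr_\alpha+s)\exp\big(-s\max\{\xi_\alpha,\epsilon u\}\big),\qquad F:=\sum_\alpha w_\alpha.
\]
If $\vr_\alpha\le u_-$, then $f_\alpha(\vr_\alpha+s)\le\e^{-K\eta u^2/2}\le N^{-3}$. Hence
\begin{equation}\label{eq:w}
w_\alpha\le u^{-6},\qquad w_\alpha\le f_\alpha(\vr_\alpha+s)\le\one_{\{\vr_\alpha>u_-\}}+N^{-3}.
\end{equation}
We claim that, for any measurable functions $Z_\alpha:\R^m\to[-1,1]$,
\begin{equation}\label{eq:palm}
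\sum_\alpha\Big|\E\big[\one_{I_\alpha}(\vr_\alpha)Z_\alpha(Y)\big]-\E\big[w_\alpha Z_\alpha(Y+sh_\alpha)\big]\Big|\le C/K.
\end{equation}
We make three replacements.

First, $|f_\alpha(t)-\one_{I_\alpha}(t)|\le\sum_y\e^{-Ku|t-y|}$, where $y\ge u$ runs over the finite endpoints of $I_\alpha$. By Lemma~\ref{lem:sites}(ii), replacing $\one_{I_\alpha}$ by $f_\alpha$ costs at most $Cp_\alpha(u)/K$.

Second, apply \eqref{eq:shift} with $h=sh_\alpha$ to the positive and negative parts of $f_\alpha Z_\alpha$. This replaces $\E[f_\alpha(\vr_\alpha)Z_\alpha(Y)]$ by
\[
\E\big[f_\alpha(\vr_\alpha+s)\e^{-s\xi_\alpha}Z_\alpha(Y+sh_\alpha)\big],
\]
at a cost of at most $Cs^2\E f_\alpha(\vr_\alpha)\le Cs^2p_\alpha(u)$.

Third, replacing $\xi_\alpha$ by $\max\{\xi_\alpha,\epsilon u\}$ costs at most
\[
\E\big[f_\alpha(\vr_\alpha+s)\e^{-s\xi_\alpha};\,\xi_\alpha\le\epsilon u\big]\le N^{-3\gamma}p_\alpha(u)+CN^{-3},
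\]
by \eqref{eq:w}, Lemma~\ref{lem:sites}(iii) and \eqref{eq:raise}.

Since $s^2\le C/u\le C/K$, summing over $\alpha$ proves \eqref{eq:palm}. The choice $Z_\alpha=1$ gives $|\E F-\lambda|\le C/K$.

\medskip\noindent\textbf{Step 3: concentration of $F$.} As a function of $Y$, $F$ is bounded and Lipschitz. Almost everywhere,
\[
\nabla F=\sum_\alpha a_\alpha v_\alpha+\nabla^2H\sum_\alpha a'_\alpha h_\alpha,\qquad|a_\alpha|\le Kuw_\alpha,\quad|a'_\alpha|\le sw_\alpha.
\]
The operator norm of $\nabla^2H$ is at most $\Lambda$, and $h_\alpha$ is a bounded multiple of $v_\alpha$. So (A4) and \eqref{eq:w} give
\[
|\nabla F|^2\le CK^2u^2\sum_{\alpha,\beta}|G(\alpha,\beta)|w_\alpha w_\beta
\le CK^2u^2\Big(u^{-6}F+\sum_{\alpha\approx\beta}w_\alpha w_\beta+\frac{\delta F^2}{\log N}\Big).
\]
By \eqref{eq:close} and \eqref{eq:w}, the middle sum has expectation at most $CN^{-\gamma}$. Recall that $K\le Cu$, $u^2\le C\log N$ and $K^2\delta=K^{-2}$. The Poincar\'e inequality now yields
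\[
\Var F\le CK^{-2}(1+\E F^2)\le CK^{-2}(1+\Var F).
\]
As $K$ is large, $\Var F\le CK^{-2}$. Together with Step 2 this gives
\begin{equation}\label{eq:conc}
\E|F-\lambda|\le C/K.
\end{equation}

\medskip\noindent\textbf{Step 4: Stein's identity.} Let $|\vartheta|\le1$ and $W_\alpha(y):=\sum_{\beta\ne\alpha}\one_{I_\beta}(\ip{v_\beta}y)$. By \eqref{eq:palm},
\begin{align*}
\E[W\vartheta(W)]&=\sum_\alpha\E\big[\one_{I_\alpha}(\vr_\alpha)\vartheta(W_\alpha(Y)+1)\big]\\
&=\sum_\alpha\E\big[w_\alpha\vartheta(W_\alpha(Y+sh_\alpha)+1)\big]+O(1/K).
\end{align*}
The shift by $sh_\alpha$ moves every $\vr_\beta$ by at most $\Lambda s\le\eta u$. It moves $\vr_\beta$ by at most $\Lambda s\tau$ if $\beta\ne\alpha$ is not close to $\alpha$. Hence $W_\alpha(Y+sh_\alpha)=W$ unless one of the following events occurs. For each of them we bound the sum over $\alpha$ of the expectation of $w_\alpha$ on that event.
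\begin{enumerate}
\item[i.] $\vr_\alpha\in I_\alpha$. By \eqref{eq:w} the sum is at most $u^{-6}\lambda$.
\item[ii.] $\vr_\beta>u_-$ for some $\beta\approx\alpha$. By \eqref{eq:close} and \eqref{eq:w} the sum is at most $CN^{-\gamma}$.
\item[iii.] Some $\vr_\beta$ lies within $\Lambda s\tau$ of an endpoint of $I_\beta$. This event $\mathcal B$ does not depend on $\alpha$. Lemma~\ref{lem:sites}(ii) gives $\Prob(\mathcal B)\le Cus\tau\le C\sqrt\delta$. So the sum is $\E[F;\mathcal B]\le\E|F-\lambda|+\lambda\Prob(\mathcal B)\le C/K$.
\end{enumerate}
Using \eqref{eq:conc} once more,
\[
\E[W\vartheta(W)]=\E[F\vartheta(W+1)]+O(1/K)=\lambda\E\vartheta(W+1)+O(1/K).
\]
By \eqref{eq:stein} this proves \eqref{eq:main}.

For \eqref{eq:indep}, fix $M$ and define $u_M$ by $\sum_\alpha p_\alpha(u_M)=M$. For $u\ge u_M$, Lemma~\ref{lem:sites}(i) gives $\max_\alpha p_\alpha(u)\le N^{-c}$. So, by \eqref{eq:main}, both terms in \eqref{eq:indep} equal $\exp(-\sum_\alpha p_\alpha(u))+o(1)$, uniformly in $u\ge u_M$. For $u<u_M$ both terms are at most $\e^{-M}+o(1)$, by monotonicity. Let $M\to\infty$. \qed

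\subsection{Proof of Theorem~\ref{thm:stat}}

Put $Y:=g_N^{-1/2}(\vr_\alpha)_{\alpha\in V_N}$, and let $v_\alpha$ be the columns of $g_N^{1/2}$. By \eqref{eq:comp}, the Hamiltonian of $Y$ has Hessian between $\Lambda^{-1}$ and $\Lambda$. This gives (A1) and (A2). The Gram matrix of the $v_\alpha$ is $g_N$. Since $g$ tends to zero and every $g_N$ is invertible, $\sup_{\alpha\ne0}g(\alpha)<g(0)$. So (A3) holds after enlarging $\Lambda$. Assumption (A4) holds with $G=g_N$ and
\begin{equation}\label{eq:delta}
\delta_N:=\log N\cdot\sup\big\{|g(\alpha)|:\|\alpha\|_\infty>N^{\gamma/d}/3\big\},
\end{equation}
which tends to zero by \eqref{eq:berman}.

The function $\Phi_1''$ lies between two positive constants, so $b_N\asymp1/a_N\asymp\sqrt{\log N}$. Also, for all real $y$,
\[
y\le\Phi_1(b_N+a_Ny)-\Phi_1(b_N)\le y+Ca_N^2y^2.
\]
By dominated convergence, $N\Prob(\vr_0>b_N+a_Nz)\to\e^{-z}$ for every $z$.

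Let $R\subset[0,1]^d\times(z_0,\infty]$ be a finite union of rectangles. The number of points in $R$ is a variable $W$ as in Theorem~\ref{thm:main}, with $u=b_N+a_Nz_0$ and $M$ independent of $N$. By stationarity, $\E W\to\int_R\e^{-z}\De t\,\De z$. By \eqref{eq:main}, $\Prob(W=0)-\e^{-\E W}\to0$. These are the two conditions of Kallenberg's criterion \cite[Theorem 4.7]{Kallenberg}, so the point process converges. The statement on the maximum follows. It is uniform in $z$ because the limit is continuous. \qed

\section{Proofs for the examples of Section~\ref{sec:examples}}\label{sec:proofex}

For finite $D\subset\Z^d$, let $Q_D$ be the restriction of $Q$ to $D$ and let $G_D:=Q_D^{-1}$. We write $Q_N$ and $G_N$ when $D=V_N$. For $a\in\R^D$,
\begin{equation}\label{eq:var}
\ip a{G_Da}=\sup\big\{2\ip a\psi-\ip\psi{Q\psi}:\psi\text{ finitely supported in }D\big\}.
\end{equation}
Parseval's identity therefore gives
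\begin{equation}\label{eq:GD}
\|q\|_\infty^{-1}|a|^2\le\ip a{G_Da}\le\sum_{\alpha,\beta}g(\alpha-\beta)a_\alpha a_\beta.
\end{equation}

\subsection{Proofs for convex potentials}

\begin{lemma}\label{lem:box}
Let $\vr$ be a centered field on $V_N$ whose Hamiltonian has Hessian between $\Lambda^{-1}Q_N$ and $\Lambda Q_N$. Then, for $N$ large, both $(\vr_\alpha)_\alpha$ and the family of the $2N$ variables $\pm\vr_\alpha$ satisfy {\rm(A1)--(A4)}. The constant in these assumptions and the sequence $\delta_N\to0$ depend only on $\Lambda$ and $q$.
\end{lemma}

\begin{proof}
Take $Y:=Q_N^{1/2}\vr$, and let $v_\alpha$ be the columns of $G_N^{1/2}$. Then (A1) and (A2) hold as in the previous proof. By \eqref{eq:GD}, the $2\times2$ principal submatrices of $G_N$ have eigenvalues in $[\|q\|_\infty^{-1},2g(0)]$. Hence the cosine of the angle between $v_\alpha$ and $v_\beta$ stays away from $\pm1$ for $\alpha\ne\beta$. The pair $v_\alpha,-v_\alpha$ has negative inner product, so (A3) holds for both families.

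By \eqref{eq:GD}, (A4) holds with the matrix whose entry at $((\alpha,\iota),(\beta,\iota'))$ is $\iota\iota'g(\alpha-\beta)$, where $\iota,\iota'\in\{\pm1\}$. We may take $\delta_N$ to be twice the expression \eqref{eq:delta}, with $\gamma/2$ in place of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Choose $\Lambda\ge 2$ with $\Lambda^{-1}\le U''\le\Lambda$. Since $U$ is even, all the fields involved are symmetric. Lemma~\ref{lem:box} gives the statement on $\Prob_N$.

On a large torus, the Hamiltonian $H':=H+\mu|\vr|^2/2$ has Hessian between $\Lambda^{-1}Q'$ and $\Lambda Q'$, where $Q'$ is the periodized version of $Q+\mu$. Let $\Gamma$ be the restriction of $(Q')^{-1}$ to $V_N$. Write $\vr=Py+z$, where $y=\vr|_{V_N}$, the function $Py$ is the extension of $y$ of minimal $Q'$-energy, and $z$ vanishes on $V_N$. Then
\[
\ip\vr{Q'\vr}=\ip y{\Gamma^{-1}y}+\ip z{Q'z}.
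\]
So $H'(Py+z)-\ip y{\Gamma^{-1}y}/(2\Lambda)$ is convex in $(y,z)$, while $H'(Py+z)-\Lambda\ip y{\Gamma^{-1}y}/2$ is concave in $y$. Integrate $\e^{-H'}$ over $z$. Pr\'ekopa's theorem (see \cite{BrL}) and H\"older's inequality show that the marginal on $V_N$ satisfies \eqref{eq:comp} with $\Gamma$ in place of $g_N$.

As $m\to\infty$ and then $\mu\downarrow0$, we have $\Gamma\to g_N$. The marginals are even and have uniformly controlled Hessians. Hence they are tight, their logarithmic densities are precompact for locally uniform convergence, and \eqref{eq:comp} passes to the limit. Stationarity and symmetry are inherited from the torus.
\end{proof}

\subsection{Proofs for non-convex potentials}

We drop the index $N$ from $\Prob_N,\E_N,B_N,\bar a_N,\bar b_N$. Here $H$ is the Hamiltonian on $V_N$, so that $\e^{-H}=\sum_\omega\e^{-H_\omega}$. Given $\omega$, the field is symmetric and Lemma~\ref{lem:box} applies, uniformly in $\omega$. In particular, averaging \eqref{eq:herbst} over $\omega$,
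\begin{equation}\label{eq:subg}
\E\,\e^{\ip a\vr}\le\e^{\Lambda\ip a{G_Na}/2},\qquad a\in\R^{V_N}.
\end{equation}
For $\psi\in\R^{V_N}$ with $\psi_\alpha=1$, let $\partial_\psi$ be the derivative in direction $\psi$. Integration by parts gives
\begin{equation}\label{eq:ibp}
-p_\alpha'(t)=\E[\partial_\psi H;\,\vr_\alpha>t],\qquad
-\frac{\De}{\De t}\Prob(\vr_\alpha>t\mid\omega)=\E[\partial_\psi H_\omega;\,\vr_\alpha>t\mid\omega].
\end{equation}

\begin{lemma}\label{lem:direction}
For $\eta\in(0,1/2)$ there are $R$ and $C_\eta$ such that the following holds for all $N$ and $\alpha\in V_N$. Let $D:=V_N\cap(\alpha+[-R,R]^d)$ and $\psi:=G_D(\alpha,\cdot)/G_D(\alpha,\alpha)$, extended by zero.
\begin{enumerate}
\item[\rm(i)] If $D$ is the whole cube $(\alpha+[-R,R]^d)\cap\Z^d$, then $G_N(\alpha,\alpha)\ge G_D(\alpha,\alpha)\ge(1-\eta)g(0)$.
\item[\rm(ii)] $|\partial_\psi H-\vr_\alpha/G_N(\alpha,\alpha)|\le C_\eta+C\eta Z_\alpha$, where $Z_\alpha\ge0$ and $\E\,\e^{Z_\alpha^2}\le2$.
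\item[\rm(iii)] $\zeta_\alpha:=\partial_\psi H_\omega-\partial_\psi H$ satisfies $\E[\e^{r\zeta_\alpha}\mid\vr]\le\e^{Cr^2}$ for all real $r$.
\end{enumerate}
The constant $C$ does not depend on $\eta$. Furthermore, uniformly in $N$ and $\alpha$,
\begin{equation}\label{eq:tail}
p_\alpha(t)\le\exp\Big(-(1-o(1))\frac{t^2}{2g(0)}\Big)\qquad\text{as }t\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
Parametrize the finite or infinite boxes $\Pi\ni0$ by the distances from $0$ to their faces. The parameter space $(\Z_{\ge0}\cup\{\infty\})^{2d}$ is compact. Define $G_\Pi(0,0)$ by \eqref{eq:var}. It equals $g(0)$ for $\Pi=\Z^d$, because trigonometric polynomials are dense in $L^2(q\,\De\theta)$.

The map $\Pi\mapsto G_\Pi(0,0)$ is continuous. Indeed, if $\Pi_j\to\Pi$, then eventually $\Pi_j\subset\Pi$, and every finite subset of $\Pi$ is eventually contained in $\Pi_j$. The continuous functions $G_{\Pi\cap[-R,R]^d}(0,0)$ increase to $G_\Pi(0,0)$ as $R\to\infty$, and by Dini's theorem they do so uniformly. For $R$ large this gives (i), and also
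\[
0\le1/G_D(\alpha,\alpha)-1/G_N(\alpha,\alpha)\le\eta^2\qquad\text{for all }N\text{ and }\alpha.
\]

(ii) Let $\psi^*:=G_N(\alpha,\cdot)/G_N(\alpha,\alpha)$. Then $\ip{\psi^*}{Q\vr}=\vr_\alpha/G_N(\alpha,\alpha)$, and
\[
\ip{\psi-\psi^*}{Q(\psi-\psi^*)}=1/G_D(\alpha,\alpha)-1/G_N(\alpha,\alpha)\le\eta^2.
\]
We have
\[
\partial_\psi H-\frac{\vr_\alpha}{G_N(\alpha,\alpha)}=\ip{\psi-\psi^*}{Q\vr}+\sum_e\big(U'((L\vr)_e)-(L\vr)_e\big)(L\psi)_e.
\]
By \eqref{eq:subg}, the first term has sub-Gaussian norm at most $C\eta$. For the second term, note that $\sum_e|(L\psi)_e|\le C_R$ and $|U'(t)-t|\le\eta|t|/C_R+C'_\eta$. The variables $(L\vr)_e$ have bounded sub-Gaussian norms by \eqref{eq:subg}. The triangle inequality for this norm proves (ii).

(iii) We have $\ip\psi{Q\psi}=1/G_D(\alpha,\alpha)\le\|q\|_\infty$. So the second derivatives of $H$ and $H_\omega$ in direction $\psi$ are bounded by $C$. Hence
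\[
\E[\e^{r\partial_\psi H_\omega}\mid\vr]\le\e^{Cr^2}\sum_\omega\e^{H(\vr)-H_\omega(\vr-r\psi)}=\e^{Cr^2+H(\vr)-H(\vr-r\psi)}\le\e^{2Cr^2+r\partial_\psi H}.
\]

Finally, \eqref{eq:ibp}, (ii) and Jensen's inequality give, for $t\ge0$,
\[
-(\log p_\alpha)'(t)\ge t/g(0)-C_\eta-C\eta\sqrt{\log(2/p_\alpha(t))}.
\]
Let $t\ge1$. If $p_\alpha(t)\le\e^{-t^2/(2g(0))}$, there is nothing to prove. Otherwise the square root is at most $Ct$ throughout $[0,t]$, and integration gives $-\log p_\alpha(t)\ge t^2/(2g(0))-C_\eta t-C\eta t^2$. As $\eta$ is arbitrary, \eqref{eq:tail} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonconvex}]
Let $S(t):=\sum_{\alpha\in V_N}\Prob(\vr_\alpha>t\mid\omega)$, so that $S(B)=1$. Fix $\eta\in(0,1/2)$, and take $R$, $D=D_\alpha$ and $\psi=\psi^\alpha$ from Lemma~\ref{lem:direction}.

\medskip\noindent\textbf{Step 1: $B/\bar b\to1$.} By \eqref{eq:tail}, $\E S((1+\eta)\bar b)\to0$. So $B\le(1+\eta)\bar b$ with probability tending to one.

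For the lower bound, choose at least $c_RN$ whole cubes $D_\alpha\subset V_N$, so far apart that no $(L\vr)_e$ involves two of them. They are conditionally independent given the $\sigma$-field $\mathcal F$ generated by the heights outside them. Let $\mathcal G_\alpha$ be the event that $|\vr|\le\sqrt{\bar b}$ on $D_\alpha$ and at all sites interacting with $D_\alpha$. By \eqref{eq:subg}, $\Prob(\mathcal G_\alpha)\to1$ uniformly in $\alpha$.

Put $t:=(1-\eta)\bar b+\sqrt{\bar b}$. Since $U(x)=x^2/2+o(x^2)$, on $\mathcal G_\alpha$ we have
\[
H(\vr+t\psi)-H(\vr)\le\frac{t^2}{2G_{D_\alpha}(\alpha,\alpha)}+o(\bar b^2)\le(1-\eta+o(1))\log N.
\]
Translating the field by $t\psi$ therefore gives
\[
\Prob\big(\vr_\alpha\ge(1-\eta)\bar b\mid\mathcal F\big)\ge N^{-1+\eta-o(1)}\,\Prob(\mathcal G_\alpha\mid\mathcal F).
\]
By Markov's inequality, the sum of the right-hand sides over the cubes tends to infinity in probability. Conditional independence now yields $\Prob(\max\vr<(1-\eta)\bar b)\to0$.

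On the other hand, Theorem~\ref{thm:main} gives $\Prob(\max\vr\le B\mid\omega)\to\e^{-1}$, uniformly in $\omega$. Hence $\Prob(B<(1-\eta)\bar b)\to0$.

\medskip\noindent\textbf{Step 2: $S(B+\bar az)\to\e^{-z}$ in probability.} Let $\eta'\in(0,\eta)$ be small, and set
\[
\mathcal B_\alpha:=\big\{\vr_\alpha>(1-\eta')\bar b,\ |\partial_\psi H_\omega-1/\bar a|>C_1\eta\bar b\big\}.
\]
Recall that $1/\bar a=\bar b/g(0)$. Take $C_1$ large, independently of $\eta$, and $N$ large. By Lemma~\ref{lem:direction}, $\mathcal B_\alpha$ can then occur only in one of four cases. In each case we bound the sum of the probabilities over $\alpha$, using \eqref{eq:tail} and Lemma~\ref{lem:direction}.
\begin{enumerate}
\item[i.] $D_\alpha$ is not a whole cube and $\vr_\alpha>(1-\eta')\bar b$. The sum is at most $N^{1-1/d-(1-\eta')^2+o(1)}$.
\item[ii.] $\vr_\alpha>(1+\eta)\bar b$. The sum is at most $N^{1-(1+\eta)^2+o(1)}$.
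\item[iii.] $Z_\alpha>2\sqrt{\log N}$. The sum is at most $2N^{-3}$.
\item[iv.] $|\zeta_\alpha|>\eta\bar b$ and $\vr_\alpha>(1-\eta')\bar b$. The sum is at most $N^{1-(1-\eta')^2-c\eta^2+o(1)}$.
\end{enumerate}
For $\eta'$ small in terms of $\eta$ and $d$, this shows that $\sum_\alpha\Prob(\mathcal B_\alpha)\le N^{-c'}$ for some $c'>0$.

By \eqref{eq:shift} applied conditionally on $\omega$, the variables $\partial_\psi H_\omega$ are uniformly sub-Gaussian. Truncating them at a large multiple of $\bar b$, we see that
\[
\Delta:=\sum_\alpha\E\big[|\partial_\psi H_\omega-1/\bar a|;\,\mathcal B_\alpha\,\big|\,\omega\big]
\]
satisfies $\E\Delta\to0$. By \eqref{eq:ibp}, for all $t\ge(1-\eta')\bar b$,
\[
|S'(t)+S(t)/\bar a|\le C_1\eta\,\bar b\,S(t)+\Delta.
\]
By Step 1, with probability tending to one this holds for all $t$ between $B$ and $B+\bar az$. Now $\bar a\bar b=g(0)$ and $S(B)=1$. Gronwall's inequality therefore gives $|S(B+\bar az)-\e^{-z}|\le C_z(\eta+\Delta)$. Since $\eta$ is arbitrary, Step 2 is proved.

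\medskip\noindent\textbf{Step 3: conclusion.} Conditionally on $\omega$, apply Theorem~\ref{thm:main} to the $2N$ variables $\pm\vr_\alpha$, at a level $u=B+\bar az_0$. By symmetry, the mean number of exceedances of a level $t$ is $S(t)$ for each sign. Step 2 and \eqref{eq:main} verify Kallenberg's conditions on $\{\pm\}\times(-\infty,\infty]$, in probability. This proves the convergence of the two point processes.

In particular, $(\max\vr-B)/\bar a$ and $(-\min\vr-B)/\bar a$ converge jointly to two independent Gumbel variables. The difference of two such variables has distribution function $1/(1+\e^{-z})$.
\end{proof}

\subsection{Proof for the Biskup--Koteck\'y model}

\begin{proof}[Proof of Theorem~\ref{thm:BK}]
We identify $\omega$ with a family of conductances $\omega_e\in\{1,\kappa\}$. Given $\omega$, the field is Gaussian with precision matrix $Q_\omega=\sum_e\omega_e\nabla_e\nabla_e^{T}$, where $\ip{\nabla_e}\vr$ is the gradient of $\vr$ along $e$. Put $\Theta:=\#\{e:\omega_e=1\}$. The law of $\omega$ is proportional to
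\[
\big(p/(1-p)\big)^{\Theta}(\det Q_\omega)^{-1/2}.
\]
It satisfies the FKG lattice condition, as observed by Buchholz \cite{Buchholz}. Indeed, the mixed second derivatives of $-\frac12\log\det Q_\omega$ are $\frac12\ip{\nabla_e}{Q_\omega^{-1}\nabla_f}^2\ge0$. So $\omega$ is positively associated \cite{FKG}.

Let $\sigma_\alpha^2:=Q_\omega^{-1}(\alpha,\alpha)\in[(2d\kappa)^{-1},g(0)]$. Then $B$ solves $\sum_\alpha\Prob(\mathcal N(0,1)>B/\sigma_\alpha)=1$. This equation does not involve $p$. It defines $B$ for all $\omega$ with entries in $[1,\kappa]$, and it implies $c\sqrt{\log N}\le B\le\bar b$ for large $N$.

Fix an edge $e$ and let $\chi:=Q_\omega^{-1}\nabla_e$. Then $\partial\sigma_\alpha^2/\partial\omega_e=-\chi_\alpha^2$. Implicit differentiation gives
\[
-\frac{\partial B}{\partial\omega_e}=B\sum_\alpha\pi_\alpha\frac{\chi_\alpha^2}{2\sigma_\alpha^2},
\]
where $\pi$ is the probability vector proportional to $\sigma_\alpha^{-1}\e^{-B^2/(2\sigma_\alpha^2)}$. By Mills' inequality and the equation for $B$, the normalizing sum is bounded below. Hence $\max_\alpha\pi_\alpha\le CN^{-c}$.

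Next, $\ip{\nabla_e}\chi^2\le\ip\chi{Q_\omega\chi}=\ip{\nabla_e}\chi$, so $\chi$ has Dirichlet energy at most one. The Sobolev inequality on $\Z^d$ gives $\|\chi\|_{2d/(d-2)}\le C$. By H\"older's inequality,
\[
\sum_\alpha\pi_\alpha\chi_\alpha^2\le\|\pi\|_{d/2}\,\|\chi\|_{2d/(d-2)}^2\le C\Big(\max_\alpha\pi_\alpha\Big)^{1-2/d}.
\]
So there is $c_1>0$ such that, for large $N$, changing one $\omega_e$ from $\kappa$ to $1$ increases $B$ by an amount in $[0,N^{-c_1}]$.

We now argue as in Newman's covariance inequality \cite{Newman}. Both $B$ and $N^{-c_1}\Theta-B$ are decreasing in $\omega$, so their covariance is non-negative. Indicating the parameter by a subscript, this reads
\[
\Var_pB\le N^{-c_1}\Cov_p(B,\Theta)=N^{-c_1}p(1-p)\frac{\De}{\De p}\E_pB.
\]
Consequently $\int_0^1\Var_pB_N\,\De p\le N^{-c_1}\bar b_N$. It follows that
\[
\sum_nn^{-1}N^{c_1/2}\Var_pB_N<\infty\qquad\text{for almost every }p.
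\]
For such $p$, Kronecker's lemma shows that $\Var_pB_N\le N^{-c_1/2}$ for all $n$ in a set of density one. Along this set $(B_N-\E_pB_N)/\bar a_N\to0$ in probability, and Theorem~\ref{thm:nonconvex} completes the proof.
\end{proof}

\end{document}
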